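\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\Dd}{{\mathcal D}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Vv}{{\mathcal V}}
\newcommand{\Zz}{{\mathcal Z}}
\newcommand{\p}{{\partial}}
\newcommand{\al}{{\alpha}}
\newcommand{\be}{{\beta}}
\newcommand{\Om}{{\Omega}}
\newcommand{\om}{{\omega}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\de}{{\delta}}
\newcommand{\De}{{\Delta}}
\newcommand{\ga}{{\gamma}}
\newcommand{\Ga}{{\Gamma}}
\newcommand{\io}{{\iota}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
\newcommand{\La}{{\Lambda}}
\newcommand{\si}{{\sigma}}
\newcommand{\Si}{{\Sigma}}
\DeclareMathOperator{\Symp}{Symp}
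\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\PD}{PD}

\newcommand{\MS}{{\medskip}}
\newcommand{\NI}{{\noindent}}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{Symplectomorphism Groups in Dimension Six and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\NI
{\bf Abstract}
Let $(M,\om)$ be a closed symplectic manifold of dimension at least six. Suppose that $[\om]$ is rational and that $c_1$ is not a multiple of $[\om]$ on $\pi_2(M)$. We prove that the symplectomorphism group of $M$ has infinitely many nonzero rational homotopy groups. If the spherical part of $H_2(M)$ has rank at least three, then infinitely many of these groups are infinite dimensional. For example, $\pi_2\Symp(S^2\times S^2\times S^2)$ has infinite rank when the spheres have areas $2,1,1$. The elements we construct are smoothly trivial, and each is destroyed by an arbitrarily small change in $[\om]$. We also find a toric $6$-manifold whose symplectic mapping class group is not finitely generated. Thus the finiteness and stability theorems known for rational ruled surfaces both fail in every higher dimension.
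\MS

\section{Introduction}

In the basic four dimensional examples, the group $\Symp(M,\om)$ of symplectomorphisms has a small homotopy type that seldom changes with $\om$. Gromov~\cite{G} proved that for $S^2\times S^2$ with factors of equal area it retracts to a compact Lie group. When the ratio $\mu$ of the areas exceeds $1$, the work of Abreu~\cite{A} and Abreu--McDuff~\cite{AM} shows that its rational homotopy has total rank four. McDuff~\cite{M} proved that its homotopy type is constant for $\mu$ in each interval $(\ell,\ell+1]$. She traced the change at an integer to the appearance of $J$-holomorphic spheres in a single new homology class. Stability theorems of the same kind now hold for many other rational and ruled surfaces~\cite{Bu2,ALLP}; see~\cite{CPP} for the inflation lemma behind them. In contrast, the symplectic mapping class group of a K3 surface can contain infinitely generated pieces, as was found by Sheridan--Smith~\cite{SS} and Smirnov~\cite{Sm}.

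The introduction to~\cite{M} raises the problem of what happens in higher dimensions. Here one can detect classes that come from compact Lie groups (see K\c edra--McDuff~\cite{KM}). One can also compare $\Symp(M,\om)$ with $\Diff(M)$ in particular examples by studying rational curves, as in Seidel~\cite{Se2}, L\^e--Ono~\cite{LO} and, recently, Smith--Ward~\cite{SW}. These results leave room for the possibility that a manifold such as $S^2\times S^2\times S^2$ behaves like its four dimensional relative, with homotopy groups of finite rank that change only across a locally finite set of walls.

We show that this is far from true, and that the failure is quite general. In dimension four the adjunction formula severely limits the classes that can contain embedded $J$-holomorphic spheres. In dimension six and higher, \emph{every} spherical class $A$ with $\om(A)=0$ and $c_1(A)$ sufficiently negative gives an element $\rho_A$ in the homotopy of $\Symp(M,\om)$. The construction is modelled on Kronheimer's families of symplectic forms~\cite{K}, and $\rho_A$ is an analog of the fragile elements of~\cite{AM,M}.

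The main difficulty is to show that the $\rho_A$ are nonzero. In~\cite{M} this step uses inflation and a knowledge of the limiting group as $\mu\to\infty$, neither of which is available to us. Instead we observe that a linear relation among the $\rho_A$ produces a symplectic fibration over a sphere whose fiberwise Gromov--Witten invariants record the coefficients of the relation. We then prove that these invariants are controlled by a linear system of differential equations that depends only on $M$ and has a finite dimensional space of solutions.

\subsection{Statement of main results}

Throughout, $(M,\om)$ is a closed connected symplectic manifold of dimension $2n\ge 6$, and $b$ is the sum of its Betti numbers. Let $\Ga$ be the image of $\pi_2(M)$ in $H_2(M;\Q)$. For $m\ge1$ put
$$
W_m=\{A\in\Ga:\ \om(A)=0,\ \ c_1(A)=3-n-m\}.
$$
The second condition says that spheres in class $A$ are expected to occur in real codimension $2m$ in the space of almost complex structures. It implies that $c_1(A)<0$. By a \emph{relation} among elements $\rho_A$, $A\in W_m$, of an abelian group $G$ we mean a finitely supported rational vector $(n_A)$ such that $\sum n_A\rho_A=0$ in $G\otimes\Q$.

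\begin{thm}\label{thm:main}
To each $A\in W_m$ one can associate an element $\rho_A\in\pi_{2m-2}\Symp(M,\om)$ so that the following hold.
\begin{itemize}
\item[(i)] $\rho_A$ is trivial in $\pi_{2m-2}\Diff(M)$. If $\tau$ is a closed $2$-form with $\tau(A)>0$, then $\rho_A$ becomes trivial in $\pi_{2m-2}\Symp(M,\om+\eps\tau)$ for all small $\eps>0$.
\item[(ii)] For each $m\ge2$, the space of relations among the $\rho_A$, $A\in W_m$, has dimension at most $2b^2$.
\item[(iii)] There is $m_0=m_0(M,\om)$ such that for $m\ge m_0$ the $\rho_A$, $A\in W_m$, are linearly independent over $\Q$.
\end{itemize}
\end{thm}

The continuation of $\rho_A$ to nearby forms is defined in \S\ref{ss:bi}.

\begin{cor}\label{cor:main}
Suppose that $[\om]$ is rational and that $c_1|_\Ga$ is not a multiple of $\om|_\Ga$. Then the kernel of
$$
\pi_k\Symp(M,\om)\otimes\Q\longrightarrow\pi_k\Diff(M)\otimes\Q
$$
is nonzero for infinitely many $k$. If $\Ga$ has rank at least $3$, it is infinite dimensional for infinitely many $k$.
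\end{cor}

In particular the identity component of $\Symp(M,\om)$ does not have the homotopy type of a finite complex, and in the second case it is not even of finite type. If $c_1|_\Ga\ne0$ and $\Ga$ has rank at least $2$, the hypotheses hold for a dense set of symplectic forms on $M$. By part $(i)$ of the theorem, each of these forms lies on a wall across which rational homotopy classes disappear. So the walls are dense.

\begin{cor}\label{cor:spheres}
Let $\om$ be a product form on $S^2\times S^2\times S^2$ whose three areas are rational and not all equal. Then $\pi_k\Symp$ has infinite rank for infinitely many $k$. If the areas are $2,1,1$, this holds for every $k\equiv2\pmod 4$.
\end{cor}

The case $m=1$ concerns the group of components. Here we need a hypothesis on the small quantum cohomology ring, taken with generic values of the quantum parameters. By Ostrover--Tyomkin~\cite{OT} it holds for all toric Fano manifolds. Let $\Symp_h(M,\om)$ be the subgroup that acts trivially on rational cohomology.

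\begin{thm}\label{thm:pi0}
Suppose that the ring $H^*(M;\Q)$ is generated by $H^2$ and that the small quantum cohomology of $M$ is generically semisimple. Then the space of relations among the $\rho_A$, $A\in W_1$, in the abelianization of $\pi_0\Symp_h(M,\om)$ has dimension at most $3b^2$.
\end{thm}

\begin{cor}\label{cor:pi0}
The group $\pi_0\Symp(M,\om)$ is not finitely generated in either of the following cases:
\begin{itemize}
\item[(i)] $M=S^2\times(\CP^2\#\overline{\CP}{}^2)$, with a toric K\"ahler form that gives area $1$ to the first factor, to the exceptional curve and to the fiber of the ruling of the second factor;
\item[(ii)] $M=(S^2)^4$, with the product form of areas $2,1,1,1$.
\end{itemize}
\end{cor}

\NI
{\bf Further Questions}\MS

\NI$\bullet$ The sets $W_m$ are empty when $M$ is monotone. Is the rational homotopy of $\Symp(S^2\times S^2\times S^2)$ finite dimensional when the three areas are equal?\MS

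\NI$\bullet$ How far does $\rho_A$ persist on the side of its wall where $\om(A)<0$? This bears on the previous question, and also on generic irrational classes, for which the $W_m$ are again empty.\MS

\NI$\bullet$ Does Theorem~\ref{thm:pi0} hold without any hypothesis on $M$?\MS

{\bf Organization of the paper}
In \S\ref{s:out} we reduce the theorems to four propositions. The first gives the local construction of $\rho_A$ and is proved in \S\ref{s:loc}. The next two produce the differential equations and are proved in \S\ref{s:lad}. The last bounds their solutions; its proof in \S\ref{s:flat} is purely algebraic.

\section{Outline of proofs}\label{s:out}

\subsection{The basic idea}\label{ss:bi}

Recall that a $2$-form $\om$ tames $J$ if $\om(w,Jw)>0$ for all $w\ne0$. We start with a disc of cohomologous forms that are symplectic except at its center.

\begin{prop}\label{prop:disc}
Let $A\in W_m$. There are an embedded sphere $\Si\subset M$ in class $A$, an oriented closed $2m$-disc $D$ with center $0$, and smooth families of closed forms $\om_\be$ in class $[\om]$ and of almost complex structures $J_\be$, $\be\in D$, such that:
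\begin{itemize}
\item[(i)] $\om_{\be_*}=\om$ for some $\be_*\in\p D$;
\item[(ii)] $\om_\be(w,J_\be w)>0$ for all $w\ne0$, except that it vanishes when $\be=0$ and $w\in T\Si$;
\item[(iii)] $\Si$ is $J_0$-holomorphic, and as a curve in the family $\{J_\be\}$ it is regular and isolated, with sign $+1$;
\item[(iv)] each class in $H^2(M;\R)$ that is positive on $A$ has a representative $\tau$ such that, for all small $\eps>0$ and all $\be\in D$, the form $\om_\be+\eps\tau$ tames $J_\be$.
\end{itemize}
\end{prop}

Fix such a disc for each $A$. By Moser's theorem, the forms $\om_\be$ make $\p D\times M\to\p D$ into a symplectic bundle with fiber $(M,\om)$. We define
$$
\rho_A\in\pi_{2m-1}B\Symp(M,\om)=\pi_{2m-2}\Symp(M,\om)
$$
to be its classifying element. Given a closed form $\tau$ and a small $\eps$, the forms $\om_\be+\eps\tau$, $\be\in\p D$, define in the same way an element of $\pi_{2m-2}\Symp(M,\om+\eps\tau)$. This is the continuation of $\rho_A$.\MS

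\proof{ of Theorem~\ref{thm:main} $(i)$}
The bundle is smoothly trivial by construction. For small $\eps$, its continuation depends up to isomorphism only on $[\tau]$, as one sees by interpolating linearly between two representatives. If $\tau$ is chosen as in $(iv)$ above, the continuation extends over $D$ and so is trivial.\QED

We now turn a relation into a bundle over a closed manifold.

\begin{lemma}\label{le:close}
Let $(n_A)$ be a finitely supported integer vector. Suppose that $\sum n_A\rho_A=0$ in $\pi_{2m-2}\Symp(M,\om)$ if $m\ge2$, or in the abelianization of $\pi_0\Symp_h(M,\om)$ if $m=1$. Then there is a symplectic bundle $P\to B$, with a family $\{J_z\}_{z\in B}$ of tame almost complex structures on its fibers, such that:
\begin{itemize}
\item[(i)] $B=S^{2m}$ if $m\ge2$, while if $m=1$ then $B$ is a closed connected oriented surface and the monodromy is trivial on rational cohomology;
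\item[(ii)] the fiber is $(M,\om')$, where $\om'$ is a small perturbation of $\om$ in a class $[\om]-\eps c_1$;
\item[(iii)] the class $C$ of each nonconstant $J_z$-holomorphic sphere satisfies $\om(C)\ge0$;
\item[(iv)] the spheres with $\om(C)=0$ are the covers of finitely many embedded, regular, isolated spheres with classes in $W_m$, and the signed number of these in class $A$ is $n_A$.
\end{itemize}
\end{lemma}

\proof{}
For each $A$ take $|n_A|$ copies of its disc, oriented according to the sign of $n_A$. The hypothesis says that these discs can be placed disjointly in a manifold $B$ as in $(i)$ so that the symplectic bundles over their boundaries extend over the complement of their interiors. We may take the extension to be smooth. Gluing in the products $D\times M$ gives a smooth bundle $P\to B$ with closed forms $\om_z$ in class $[\om]$ on the fibers. Since the space of tame almost complex structures is contractible, the $J_\be$ extend to a family $J_z$ that is tamed by $\om_z$ away from the centers of the discs. Now $(iii)$ and $(iv)$ follow from parts $(ii)$ and $(iii)$ of Proposition~\ref{prop:disc}.

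The class $-c_1$ is positive on $W_m$. Using a partition of unity on $B$, choose closed forms $\tau_z$ on the fibers in this class that agree over each disc with the form given by Proposition~\ref{prop:disc} $(iv)$. For small $\eps>0$ the form $\om_z+\eps\tau_z$ tames $J_z$ for every $z$. These forms have constant cohomology class, and so make $P$ into a symplectic bundle.\QED

\subsection{Counting curves in the fibers}\label{ss:gw}

From now on cohomology has complex coefficients, and $H=H^*(M)$. We use the genus zero Gromov--Witten invariants of closed symplectic manifolds~\cite{FO} and their version for families~\cite{LO}; see also~\cite{M2,Bu1}.

Let $P\to B$ be any symplectic bundle with closed fiber over a closed connected oriented manifold, with homologically trivial monodromy. For a nonzero class $C$ in the rational homology of the fiber, the two-point invariants that count spheres of class $C$ in the fibers define an operator $\Phi^P_C$ on $H^*(P)$ by
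$$
\int_P\Phi^P_C(\al)\cup\al'=\langle\al,\al'\rangle_C.
$$
When $B$ is a point these are the ordinary invariants. We need the following standard properties.
\begin{itemize}
\item[(G1)] $\Phi^P_C$ is invariant under deformation of the symplectic forms. It is $H^*(B)$-linear, has degree $2-2c_1(C)$, and kills $1$. If for some fiberwise tame $J$ the space of unmarked stable maps in class $C$ consists of embedded regular spheres, or is empty, then the invariants are obtained by integrating over the corresponding space of marked curves. Only finitely many classes with area below a given bound have $\Phi^P_C\ne0$.
\item[(G2)] These operators commute with pullback by smooth maps $B'\to B$.
\item[(G3)] Suppose that $B$ is symplectic and that $H^*(P)$ surjects onto the cohomology of the fiber. Give $P$ a symplectic form by Thurston's construction~\cite{MS}. Then $\Phi^P_C$ is also the operator defined by the ordinary invariants of the manifold $P$ in class $C$.\footnote{Choose $J$ on $P$ so that the projection is holomorphic. Then the two moduli spaces coincide. So do their deformation theories, because the base directions form a trivial bundle over a curve of genus zero.}
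\item[(G4)] For a closed symplectic manifold $X$, quantum multiplication by $x\in H^2(X)$ is the operator $x\cup{}+\sum_Cx(C)\,\Phi^X_C\,q^C$. Any two of these operators commute.
\item[(G5)] The quantum cohomology of a product is the tensor product of those of its factors~\cite{HS}.
\end{itemize}

It is convenient to have a field of coefficients. Choose a translation invariant total order on $\Ga\otimes\Q$ such that $\om(C)<\om(C')$ implies $C<C'$. Let $\La$ be the field of series $f=\sum f_Cq^C$ with $f_C\in\C$ and well ordered support in $\Ga\otimes\Q$. This is a Hahn field with divisible value group, and so is algebraically closed. The semisimplicity in Theorem~\ref{thm:pi0} means that $H\otimes\La$, with the quantum product, is isomorphic to $\La^b$.

Put $\val f=\min\{\om(C):f_C\ne0\}$. Each $x\in H^2(M)$ gives a derivation $\p_xq^C=x(C)q^C$ of $\La$, and the only series killed by all the $\p_x$ are the constants. We extend $\val$ and $\p_x$ to
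$$
\Ee=\End(H)\otimes\La .
$$
Write $\Phi_C=\Phi^M_C$ and $c=c_1$, and put
$$
U_x=x\cup{}+\sum_Cx(C)\,\Phi_C\,q^C\in\Ee,\qquad U=U_c .
$$
By (G1) there is $\hbar>0$ with $\val(U_x-x\cup{})\ge\hbar$ for all $x$. Let $\De\in\End(H)$ be multiplication by $k/2$ on $H^k$. We say that $T\in\Ee$ has \emph{weight} $w$ if $\p_cT+[\De,T]=wT$. This means that $T$ is homogeneous of degree $2w$ when $q^C$ has degree $2c_1(C)$. The $U_x$ have weight $1$, and so
\begin{equation}\label{eq:U}
[U_x,U_{x'}]=0,\qquad \p_xU_{x'}=\p_{x'}U_x,\qquad \p_xU=U_x-[\De,U_x].
\end{equation}

Now let $P\to B$ be as in Lemma~\ref{le:close}. When $m=1$, assume also the hypotheses of Theorem~\ref{thm:pi0}. Then $H^*(P)\to H$ is onto. For $m=1$ this holds because $H$ is concentrated in even degrees. For $m\ge2$ the bundle is Hamiltonian since $B$ is $2$-connected, and Lalonde--McDuff~\cite{LM} prove this surjectivity for all Hamiltonian bundles over spheres.

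Choose a graded linear section $\ga\mapsto\tilde\ga$ of $H^*(P)\to H$ with $\tilde1=1$, and let $u$ be the orientation class of $B$. This identifies $H^*(P)$ with $H^*(B)\otimes H$. By (G1) and (G2), on the subspace $H\oplus uH$ we have
\begin{equation}\label{eq:first}
\tilde x\cup{}=x\cup{}+u\,\ka_x,\qquad \Phi^P_C=\Phi_C+u\,\Psi_C
\end{equation}
for some $\ka_x,\Psi_C\in\End(H)$. Put
$$
\Psi=\sum_C\Psi_Cq^C,\qquad \nu_x=\ka_x+\p_x\Psi .
$$
Thus fiberwise quantum multiplication by $\tilde x$ is $U_x+u\,\nu_x$.

\begin{lemma}\label{le:psi}
$\Psi$ and $\nu_x$ are elements of $\Ee$ of weight $1-m$. Moreover $\val\Psi\ge0$, $\Psi(1)=0$, and
$$
\Psi_A(x)=n_A\,x(A)\PD(A)\qquad\mbox{for all }A\in W_m,\ x\in H^2(M).
$$
\end{lemma}

\proof{}
The operator $\Psi_C$ has degree $2-2c_1(C)-2m$ and $\ka_x$ has degree $2-2m$. This gives the weights, and shows that $c_1$ is bounded on the support of $\Psi$. Hence $\om$ and $\om'$ differ by a bounded amount on this support, and the finiteness in (G1) implies that $\Psi\in\Ee$. By (G1) and Lemma~\ref{le:close} $(iii)$ we have $\Psi(1)=0$ and $\val\Psi\ge0$.

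Every nonconstant component of a stable map in class $A\in W_m$ has $\om$-area zero. It therefore covers one of the spheres in Lemma~\ref{le:close} $(iv)$. These all have the same negative Chern number as $A$, so there is just one such component and it is embedded. Hence $\langle\tilde x,\tilde x'\rangle_A=n_Ax(A)x'(A)$. Since $\Phi_A=0$, this is the stated formula.\QED

\subsection{Ladders}\label{ss:lad}

The next definition describes the constraint on $\nu$.

\begin{defn}\rm
Fix $m\ge1$, and let $x\mapsto\nu_x$ be a linear map $H^2(M)\to\Ee$. A \emph{ladder of length $N$} for $\nu$ is a sequence $S_0,\dots,S_N\in\Ee$, where $S_i$ has weight $1-m-i$, such that for all $x$
\begin{align}
0&=[U_x,S_0],\label{eq:l0}\\
\p_xS_0&=[U_x,S_1]+\nu_x,\label{eq:l1}\\
\p_xS_i&=[U_x,S_{i+1}],\qquad 1\le i<N.\label{eq:l2}
\end{align}
Let $\Dd_m$ be the complex vector space of all pairs $(\ka,\Psi)$, with $\ka:H^2(M)\to\End(H)$ linear and $\Psi\in\Ee$, such that $\val\Psi\ge0$, $\Psi(1)=0$, and $\nu_x=\ka_x+\p_x\Psi$ has ladders of every length.
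\end{defn}

\begin{prop}\label{prop:geom}
If $m\ge2$, the pair $(\ka,\Psi)$ of any bundle as in Lemma~\ref{le:close} belongs to $\Dd_m$.
\end{prop}

\begin{prop}\label{prop:ss}
Let $m=1$ and assume the hypotheses of Theorem~\ref{thm:pi0}. Then $\Dd_1$ meets the complex span of the pairs $(\ka,\Psi)$ of these bundles in a subspace of codimension at most $b^2$.
\end{prop}

\begin{prop}\label{prop:finite}
The linear map
$$
\Theta:(\ka,\Psi)\longmapsto\bigl(\Psi_A|_{H^2(M)}\bigr)_{A\in W_m}
$$
has rank at most $2b^2$ on $\Dd_m$. It vanishes on $\Dd_m$ for all sufficiently large $m$.
\end{prop}

\proof{ of Theorem~\ref{thm:main} $(ii)$, $(iii)$ and Theorem~\ref{thm:pi0}}
Take $r$ linearly independent relations. After multiplying them by a positive integer we can apply Lemma~\ref{le:close} to each. By Lemma~\ref{le:psi}, the images under $\Theta$ of the resulting $r$ pairs are linearly independent over $\C$. If $m\ge2$ the pairs lie in $\Dd_m$. Hence $r\le2b^2$, and $r=0$ when $m$ is large. If $m=1$, a subspace of their span of dimension at least $r-b^2$ lies in $\Dd_1$, so that $r\le3b^2$.\QED

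\proof{ of Corollaries~\ref{cor:main} and~\ref{cor:spheres}}
Since $[\om]$ is rational, the lattice $\Ga_0=\Ga\cap\ker\om$ spans the kernel of $\om$ on $\Ga\otimes\R$. The hypothesis on $c_1$ therefore gives $A\in\Ga_0$ with $c_1(A)<0$. The multiples of $A$ show that $W_m$ is nonempty for infinitely many $m$. If $\Ga$ has rank at least $3$ then $\Ga_0\cap\ker c_1\ne0$, so that each nonempty $W_m$ is infinite. Now apply Theorem~\ref{thm:main}.

For three spheres of areas $2,1,1$, the set $W_{2k}$ contains the classes $(k,j-k,-j-k)$ for all $j\in\Z$. Hence $\pi_{4k-2}\Symp$ has infinite rank for every $k\ge1$.\QED

\proof{ of Corollary~\ref{cor:pi0}}
In case $(i)$, let $Z$, $E$ and $F$ be the classes of the first factor, the exceptional curve and the fiber. Their Chern numbers are $2,1,2$, so $W_1$ contains $E-F+j(Z-F)$ for all $j\in\Z$. In case $(ii)$, $W_1$ contains $(1,-1,j-1,-j)$ for all $j$. Both manifolds are toric Fano. By Theorem~\ref{thm:pi0} the abelianization of $\pi_0\Symp_h$ has infinite rank.

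It remains to see that $\Symp_h$ has finite index in $\Symp$. A symplectomorphism preserves the lattice $H^2(M;\Z)$, the class $[\om]$ and the form $\int xx'\om^{n-2}$. By the Hodge index theorem this form is negative definite on the orthogonal complement of $[\om]$. So $\Symp$ acts on $H^2$, and hence on $H^*$, through a finite group.\QED

\section{The local model}\label{s:loc}

In this section we prove Proposition~\ref{prop:disc}. We first build the disc of forms on a negative vector bundle over $\CP^1$, and then transplant it to $M$.

Let $\Si=\CP^1$, with round area form $\si$ and canonical bundle $K=\Oo(-2)$. Consider
$$
E=K\oplus\Oo(-m)\oplus\Oo(-1)^{n-3}\longrightarrow\Si,
$$
with an ${\rm SU}(2)$-invariant Hermitian metric on each summand. The total space has complex dimension $n$, and its first Chern number on the zero section $\Si$ is $3-n-m$. We use the same notation for forms on $\Si$ and their pullbacks to $E$.

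Locally, choose a $(1,0)$-form $e$ with $\si=\frac i2e\wedge\bar e$, and unit sections of the summands, the first being $e$. Let $v_1,\dots,v_{n-1}$ be the corresponding fiber coordinates and $\nabla v_j$ their covariant differentials. Because the summands have negative curvature,
$$
\Om:=\tfrac i2\,\p\bar\p|v|^2=\tfrac i2\sum_j\nabla v_j\wedge\overline{\nabla v_j}+k(v)\,\si,
$$
where $k(v)=\sum k_j|v_j|^2$ with constants $k_j>0$.

Our parameter space is $\Bb=H^0(\Si,K\otimes E^*)$, which has complex dimension $1+(m-1)=m$. If $\be\in\Bb$ has local components $b_je$, then
$$
\theta_\be=\sum_jb_jv_j\,e,\qquad \al_\be=(i\bar b_j\,\bar e)_j
$$
define a holomorphic $1$-form on $E$ and an $E$-valued $(0,1)$-form on $\Si$. By Hodge theory and Serre duality, $\be\mapsto[\al_\be]$ is a real isomorphism $\Bb\to H^1(\Si,E)$. Let $I_\be$ be the almost complex structure on $E$ whose $(1,0)$-forms are spanned by $e$ and
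$$
\zeta_j=\nabla v_j+i\bar b_j\,\bar e .
$$
Thus $I_0$ is the given complex structure, and a section $f$ of $E$ is $I_\be$-holomorphic if and only if $\bar\p f+\al_\be=0$.

Since $\be$ is holomorphic, $d\theta_\be=\sum b_j\nabla v_j\wedge e$. Substituting $\nabla v_j=\zeta_j-i\bar b_j\bar e$, we find that the parts of type $(1,1)$ with respect to $I_\be$ are
$$
\Om^{1,1}=\tfrac i2\sum_j\zeta_j\wedge\bar\zeta_j+\bigl(k(v)-|\be|^2\bigr)\si,\qquad
(\re d\theta_\be)^{1,1}=2|\be|^2\si ,
$$
where $|\be|^2=\sum|b_j|^2$. Let $\|\be\|^2$ be the mean value of $|\be|^2$ on $\Si$, and choose $a>0$ such that $|\be|^2\le a\|\be\|^2$ everywhere, for all $\be\in\Bb$. Let $\eta_\be$ be the coexact $1$-form on $\Si$ with $d\eta_\be=2(\|\be\|^2-|\be|^2)\si$, and put
$$
\la_\be=a\,(\re\theta_\be+\eta_\be),\qquad \Om_\be=\Om+d\la_\be .
$$
These forms $\Om_\be$ are exact, depend smoothly on $\be$, and satisfy
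\begin{equation}\label{eq:tame}
\Om_\be(w,I_\be w)\ \ge\ \sum_j|\zeta_j(w)|^2+\bigl(k(v)+a\|\be\|^2\bigr)|e(w)|^2,
\end{equation}
with equality when $\be=0$.

Next we cut off. Let $V=\{|v|\le3\}$ and $D=\{\|\be\|\le\de\}$, and let $\be_*\in\p D$ be $\de$ times the identity section of $K\otimes K^*$. Choose a function $\chi$ that equals $1$ for $|v|\le1$ and $0$ for $|v|\ge2$. Define $J_\be$ in the same way as $I_\be$, but with $\al_\be$ replaced by $\chi\al_\be$, and put
$$
\hat\om_\be=\Om_{\be_*}+d\bigl(\chi\,(\la_\be-\la_{\be_*})\bigr).
$$
Then $\hat\om_{\be_*}=\Om_{\be_*}$. The pair $(\hat\om_\be,J_\be)$ equals $(\Om_\be,I_\be)$ for $|v|\le1$ and equals $(\Om_{\be_*},I_0)$ for $|v|\ge2$. On the compact set $1\le|v|\le3$ the pair $(\Om,I_0)$ is K\"ahler, and $(\hat\om_\be,J_\be)$ differs from it by $O(\de)$. We fix $\de$ so small that $\hat\om_\be$ tames $J_\be$ on this set for all $\be\in D$.

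\begin{lemma}\label{le:embed}
For each $A\in W_m$ there is an embedding $\io:V\to M$ such that $\io_*[\Si]=A$ and $\io^*\om$ is a positive constant multiple of $\Om_{\be_*}$.
\end{lemma}

\proof{}
Since $|\be_*|$ is constant, $\eta_{\be_*}=0$. Hence
$$
\Om_{\be_*}=\Om+s\re d(v_1e),\qquad s=a\de .
$$
This form is symplectic by~(\ref{eq:tame}), and $\Si$ is isotropic for it. We first show that $V$ can be shrunk towards $\Si$ by a conformally symplectic flow.

Let $R$ be the radial vector field of $E$. Let $R'$ be the vector field whose contraction with $\Om_{\be_*}$ is $\re(v_1e)$. The forms $\Om$ and $v_1e$ are homogeneous of degrees $2$ and $1$ along the fibers, so $Z=\frac12(R+sR')$ is a Liouville field for $\Om_{\be_*}$. The equations for $R'$ say that $\nabla v_j(R')=0$ for $j>1$, and that $\xi_0=e(R')$ and $\xi_1=\nabla v_1(R')$ satisfy
$$
i\bar\xi_1+s\xi_0=0,\qquad -ik(v)\bar\xi_0+s\xi_1=v_1 .
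$$
Thus $\xi_1=sv_1/(k(v)+s^2)$, and so $Z(|v|^2)\ge|v|^2$. The backward flow of $Z$ therefore carries $V$ into any given neighborhood of $\Si$.

Now represent $A$ by a map $f:S^2\to M$. Then $f^*\om$ is exact. Since $n\ge3$, the complex bundle $f^*TM$ contains a trivial subbundle of rank $2$, that is, a copy of $TS^2\otimes\C$. Gromov's $h$-principle for subcritical isotropic embeddings~\cite{G2,EM} says that under these conditions $f$ is homotopic to an isotropic embedding. The symplectic normal bundle of this embedding is determined by its Chern number $c_1(A)=3-n-m$, and so is isomorphic to that of $\Si\subset V$. By Weinstein's isotropic neighborhood theorem~\cite{MS}, the two spheres have symplectomorphic neighborhoods. Composing with the backward flow of $Z$ gives $\io$.\QED

\proof{ of Proposition~\ref{prop:disc}}
Identify $V$ with $\io(V)$. Multiply the forms $\hat\om_\be$ by the constant in Lemma~\ref{le:embed}, and extend them by $\om$ to forms $\om_\be$ on $M$. They lie in class $[\om]$, because $\chi(\la_\be-\la_{\be_*})$ is supported in the interior of $V$. Extend the $J_\be$ by one fixed $\om$-tame structure outside $V$. Then $(i)$ is clear, and $(ii)$ follows from~(\ref{eq:tame}) and the choice of $\de$.

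The normal part of the linearized Cauchy--Riemann operator of the family at $\Si$ is $(f,\be)\mapsto\bar\p f+\al_\be$. It is bijective, because $H^0(\Si,E)=0$ and $\Bb\cong H^1(\Si,E)$. This proves $(iii)$, for a suitable orientation of $D$.

Finally, since $V$ retracts to $\Si$, a class that is positive on $A$ has a representative $\tau$ that equals a positive multiple of $\si$ on $\{|v|\le1\}$. On this set $\om_\be+\eps\tau$ tames $J_\be$ for every $\eps>0$, by~(\ref{eq:tame}). On the rest of $M$ it does so for small $\eps$, by compactness. This proves $(iv)$.\QED

\section{Finding ladders}\label{s:lad}

\subsection{Bundles over $S^{2m}$, $m\ge2$}

Here the ladder comes from counting holomorphic sections over lines in $\CP^N$. Its first term is a version of the Seidel operator~\cite{Se1} for families, of the kind studied by Savelyev~\cite{Sa}. The ladder equations are an analog of the compatibility of shift operators with the quantum connection~\cite{BMO,I}. We derive them directly from (G1)--(G5).\MS

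\proof{ of Proposition~\ref{prop:geom}}
By Lemma~\ref{le:psi} we need only find a ladder of each length $N\ge1$. Let $Y$ be the torus $T^{2m-2}$, with base point $y_0$, and let $h\in H^2(\CP^N)$ be the hyperplane class.

By a theorem of Serre, every odd dimensional integral cohomology class of a finite complex has a nonzero multiple that is pulled back from a sphere. Apply this to the class of degree $2m-1$ given by $h$ on the $(2m-3)$-fold suspension of $\CP^N$, and suspend once more. After collapsing $Y$ to $S^{2m-2}$ and smoothing, we obtain a map
$$
f:\CP^N\times Y\longrightarrow\CP^N\wedge S^{2m-2}\longrightarrow S^{2m}.
$$
It is constant on $\CP^N\times\{y_0\}$, and $f^*u=hy$ for some nonzero $y\in H^{2m-2}(Y)$.

Let $Q=f^*P$. The classes $\tilde\ga$ identify $H^*(Q)$ with $H^*(\CP^N)\otimes H^*(Y)\otimes H$. Thurston's construction makes $Q$ into a closed symplectic manifold that fibers symplectically over both $\CP^N\times Y$ and $Y$. Its fiber over $y_0$ is the product $\CP^N\times M$. Let $\ell$ be the class of a line in $\CP^N\times pt$ in this fiber. Then
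$$
h(\ell)=1,\qquad \tilde x(\ell)=0,\qquad c_1(Q)(\ell)=N+1 .
$$
Choose a tame almost complex structure for which $Q\to\CP^N\times Y$ is holomorphic. Every genus zero stable map then has class $k\ell+C$ with $k\ge0$ and $C\in\Ga$. Put
$$
L=\sum_{C\in\Ga}\Phi^Q_{\ell+C}\,q^C ,
$$
where these are the ordinary invariants of $Q$. For reasons of degree, $c_1(C)$ is bounded on the support of $L$. Hence $L$ has coefficients in $\La$, as in Lemma~\ref{le:psi}.

By (G2), (G3) and~(\ref{eq:first}), the operators of quantum multiplication by $\tilde x$ and by $h$ on $H^*(Q)$ are
$$
(U_x+hy\,\nu_x)+q^\ell\,\p_xL+\dots\qquad\mbox{and}\qquad h+q^\ell L+\dots,
$$
where the dots denote terms with $k\ge2$. They commute by (G4). The terms with $k=1$ give
\begin{equation}\label{eq:comm}
[\,U_x+hy\,\nu_x,\ L\,]+[\,\p_xL,\ h\,]=0 .
\end{equation}

In the product $\CP^N\times M$ we have $h*(h^N\ga)=q^\ell\ga$ for $\ga\in H$, by (G5). Applying (G3) and (G2) to the bundle $Q\to Y$ and the point $y_0$, we see that the component of $L(h^N\ga)$ along $H^0(Y)$ is $\ga$. Define $S_i\in\Ee$ by writing its component along $H^{2m-2}(Y)$ as
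$$
y\sum_{i=0}^Nh^i\,S_i(\ga).
$$
Since $\Phi^Q_{\ell+C}$ has degree $-2N-2c_1(C)$, the weight of $S_i$ is $1-m-i$.

Now apply~(\ref{eq:comm}) to $h^N\ga$ and take the coefficient of $y$. Since $h^{N+1}=0$, the result is
$$
\sum_{i=0}^Nh^i\,[U_x,S_i]\ga\ +\ h\,\nu_x\ga\ -\ \sum_{i=0}^{N-1}h^{i+1}(\p_xS_i)\ga=0 .
$$
The coefficients of the powers of $h$ are the equations (\ref{eq:l0})--(\ref{eq:l2}).\QED

\subsection{Bundles over surfaces}

When $m=1$ the map $f$ is not available. Instead we solve the ladder equations algebraically, by a recursion similar to the one for Givental's $R$-matrix~\cite{Gi}. We assume the hypotheses of Theorem~\ref{thm:pi0} in this subsection.

Let $e_1,\dots,e_b\in\Ee$ be the rank one projections given by the splitting $H\otimes\La\cong\La^b$. We call $\tr(e_aT)$, $1\le a\le b$, the \emph{diagonal entries} of $T\in\Ee$, and we call $T$ \emph{diagonal} if it lies in the $\La$-span of the $e_a$. Each $U_x$ is diagonal. A commutator with a diagonal element has zero diagonal entries. So does $\p_xe_a$, as one sees by differentiating $e_a^2=e_a$.

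It now follows from the last equation in~(\ref{eq:U}) that $\p_x\tr(e_aU)=\tr(e_aU_x)$. So if two eigenvalues of $U$ were equal, the corresponding eigenvalues of every $U_x$ would be equal. This is impossible, because $H^2$ generates the classical cohomology ring and hence also the quantum one. Thus \emph{$U$ has distinct eigenvalues}. In particular the diagonal elements form the algebra $\La[U]$. The derivation $\p_c+\ad\De$ preserves this commutative algebra and therefore kills its idempotents. So each $e_a$ has weight $0$.

Let $\Zz_w$ be the space of linear maps $x\mapsto\xi_x\in\Ee$, with values of weight $w$, such that
\begin{equation}\label{eq:cocycle}
[U_x,\xi_{x'}]=[U_{x'},\xi_x],\qquad \p_x\xi_{x'}=\p_{x'}\xi_x .
\end{equation}

\begin{lemma}\label{le:step}
Let $\xi\in\Zz_w$, and suppose that the diagonal entries of the $\xi_x$ have no constant term. (This is automatic if $w\ne0$.) Then there are a diagonal element $F$ of weight $w$ and an element $O$ of weight $w-1$ such that
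$$
\xi_x=\p_xF-[U_x,O]\qquad\mbox{for all }x.
$$
Moreover $x\mapsto\p_xO$ belongs to $\Zz_{w-1}$.
\end{lemma}

\proof{}
For any $\xi\in\Zz_w$ there is a unique $O(\xi)$ with zero diagonal entries such that $\xi_c+[U,O(\xi)]$ is diagonal. By uniqueness it has weight $w-1$. The first equation in~(\ref{eq:cocycle}), with $x'=c$, shows that $\xi_x+[U_x,O(\xi)]$ commutes with $U$. Hence
\begin{equation}\label{eq:diag}
\xi_x+[U_x,O(\xi)]=\sum_ag_{a,x}\,e_a,\qquad g_{a,x}=\tr(e_a\xi_x).
\end{equation}
Apply $\p_{x'}$, antisymmetrize in $x$ and $x'$, and take diagonal entries. Using~(\ref{eq:U}) and~(\ref{eq:cocycle}) we get $\p_{x'}g_{a,x}=\p_xg_{a,x'}$. Also $\p_cg_{a,x}=wg_{a,x}$, which proves the remark in parentheses.

Since the $g_{a,x}$ have no constant term, it follows coefficient by coefficient that $g_{a,x}=\p_xf_a$ for some $f_a\in\La$ with $\p_cf_a=wf_a$. Put $F=\sum f_ae_a$. Differentiating $[U_x,F]=0$ shows that $\p F\in\Zz_w$. The difference $\xi-\p F$ has zero diagonal entries. So~(\ref{eq:diag}), applied to this difference, gives the required equation with $O=O(\xi-\p F)$. Differentiating that equation and antisymmetrizing gives $[U_x,\p_{x'}O]=[U_{x'},\p_xO]$, which is the last claim.\QED

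\proof{ of Proposition~\ref{prop:ss}}
For each of our bundles, the total space $P$ is symplectic. By (G3), the operators $U_x+u\nu_x$ are the parts of degree zero over $B$ of quantum multiplication in $P$. The other curve classes have positive degree over $B$, so (G4) shows that these parts commute. This is the first equation in~(\ref{eq:cocycle}) for $\nu$. The second is clear from $\nu_x=\ka_x+\p_x\Psi$. Thus $\nu\in\Zz_0$ for every pair in the span.

The vanishing of the constant terms of the diagonal entries of the $\nu_x$ imposes at most $b\cdot\dim H^2\le b^2$ linear conditions. When these hold, repeated use of Lemma~\ref{le:step} gives diagonal elements $F_i$, $i\ge0$, and elements $O_i$, $i\ge1$, of weight $-i$ such that
$$
\nu_x=\p_xF_0-[U_x,O_1],\qquad -\p_xO_i=\p_xF_i-[U_x,O_{i+1}] .
$$
Then $S_0=F_0$ and $S_i=F_i+O_i$ form ladders of every length.\QED

\section{Flat sequences}\label{s:flat}

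It remains to prove Proposition~\ref{prop:finite}. No semisimplicity is assumed here. The point is that the equations~(\ref{eq:l2}) do not involve $\nu$, and after a shift of index they do not involve $m$ either.

The eigenvalues of $\ad\De$ on $\Ee$ lie in $[-n,n]$. So for integers $j>n$ we can define $\La$-linear maps
$$
R_j=-(j+\ad\De)^{-1}\circ\ad U:\ \Ee\longrightarrow\Ee .
$$
Let $\Vv$ be the $\La$-vector space of sequences $T=(T_j)_{j>n}$ in $\Ee$ with $T_j=R_jT_{j+1}$, that is,
\begin{equation}\label{eq:rec}
(j+\ad\De)T_j+[U,T_{j+1}]=0 .
\end{equation}

\begin{lemma}\label{le:R}
\begin{itemize}
\item[(i)] There is $j_1>n$ such that for each $j\ge j_1$ the map $\Vv\to\Ee$, $T\mapsto T_j$, is injective. Its image equals that of $R_jR_{j+1}\cdots R_k$ for all large $k$. In particular $\dim_\La\Vv\le b^2$.
\item[(ii)] No $R_j$ decreases $\val$, and a product of $2n+1$ of them increases it by at least $\hbar$.
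\end{itemize}
\end{lemma}

\proof{}
Since $\dim_\La\Ee=b^2$, the images of $R_j\cdots R_k$ stabilize as $k\to\infty$ to a subspace $\Ee_j$. Clearly $R_j\Ee_{j+1}=\Ee_j$, and $\Vv$ is the inverse limit of the $\Ee_j$. Their dimensions are nondecreasing and bounded, so $R_j:\Ee_{j+1}\to\Ee_j$ is an isomorphism for large $j$. This proves $(i)$.

Up to a term that increases $\val$ by at least $\hbar$, the map $R_j$ equals the constant map $-(j+\ad\De)^{-1}\ad(c\,\cup{})$. This raises the eigenvalue of $\ad\De$ by $1$. So a product of $2n+1$ such constant maps vanishes, which proves $(ii)$.\QED

For $T\in\Vv$ and $x\in H^2(M)$ put
$$
(\nabla_xT)_j=\p_xT_j-[U_x,T_{j+1}].
$$
We call $T$ \emph{flat} if $\nabla_xT=0$ for all $x$. The flat sequences form a complex vector space $\Ff$.

\begin{lemma}\label{le:flat}
Each $\nabla_x$ maps $\Vv$ to itself, and $\dim_\C\Ff\le b^2$.
\end{lemma}

\proof{}
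Applying $\p_x$ to~(\ref{eq:rec}) gives
$$
(j+\ad\De)\p_xT_j+[U,\p_xT_{j+1}]=-[\p_xU,T_{j+1}].
$$
Using $[U,U_x]=0$ and~(\ref{eq:rec}) with index $j+1$, we also find
$$
(j+\ad\De)[U_x,T_{j+1}]+\bigl[U,[U_x,T_{j+2}]\bigr]=\bigl[\,[\De,U_x]-U_x,\ T_{j+1}\bigr].
$$
The two right hand sides agree by~(\ref{eq:U}). Subtracting, we see that $\nabla_xT$ satisfies~(\ref{eq:rec}).

Note that $\nabla_x(fT)=(\p_xf)T+f\nabla_xT$ for $f\in\La$. Suppose that some flat sequences are independent over $\C$ but not over $\La$. Take a shortest $\La$-linear relation among them, with one coefficient equal to $1$. Applying $\nabla_x$ gives a shorter relation, which must be trivial. So all the coefficients are constant, a contradiction. Hence $\dim_\C\Ff\le\dim_\La\Vv$.\QED

\begin{lemma}\label{le:end}
If a pair $(\ka,\Psi)\in\Dd_m$ has a ladder with $S_1=0$, then $\Theta(\ka,\Psi)=0$.
\end{lemma}

\proof{}
Equation~(\ref{eq:l1}) now says that $\p_x(S_0-\Psi)=\ka_x$. The left side has no constant term and the right side is constant, so both vanish. Thus $S_0-\Psi$ is constant, and $\val S_0\ge0$.

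Let $A\in W_m$. Then $A\ne0$ and $\om(A)=0$, while $\val(U_x-x\cup{})>0$. Hence the coefficient of $q^A$ in~(\ref{eq:l0}) reads $[x\cup{},\Psi_A]=0$. Applying this to $1\in H$ gives $\Psi_A(x)=x\cup\Psi_A(1)=0$.\QED

\proof{ of Proposition~\ref{prop:finite}}
Put $p=\max(m,j_1)$. Choose $N$ so large that the image of $R_{p+1}\cdots R_{N+m-2}$ is the stable one described in Lemma~\ref{le:R} $(i)$. Let $\Ll$ be the complex vector space whose elements are a pair in $\Dd_m$ together with a ladder of length $N$ for it. It surjects onto $\Dd_m$.

Given an element of $\Ll$, put $T_j=S_{j-m+1}$ for $m\le j\le N+m-1$. Then $T_j$ has weight $-j$, and by~(\ref{eq:l2})
\begin{equation}\label{eq:T}
\p_xT_j=[U_x,T_{j+1}],\qquad m\le j\le N+m-2 .
\end{equation}
For $x=c$ this is~(\ref{eq:rec}). Hence $T_j=R_jT_{j+1}$ whenever in addition $j>n$. By the choice of $N$ there is a unique $\hat T\in\Vv$ with $\hat T_{p+1}=T_{p+1}$, and then
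$$
\hat T_j=T_j\qquad\mbox{for }\ \max(m,n+1)\le j\le p+1 .
$$
By~(\ref{eq:T}), the element $\nabla_x\hat T$ of $\Vv$ vanishes at the index $p\ge j_1$. It is therefore zero. So we have defined a linear map $\Ll\to\Ff$, and its kernel has codimension at most $b^2$.

If $m>n$, then $S_1=T_m=0$ on this kernel. If $m\le n$, then $T_{n+1}=0$ on the kernel, and we descend as follows. If $T_{j+1}=0$ with $j\ge m$, then $T_j$ is constant by~(\ref{eq:T}), and so is an endomorphism of $H$ of degree $-2j$. Requiring in turn that $T_n,\dots,T_m$ vanish therefore imposes at most $\dim\End(H)=b^2$ further linear conditions. In both cases $S_1=0$ on a subspace of $\Ll$ of codimension at most $2b^2$. The first claim now follows from Lemma~\ref{le:end}.

For the second claim let $m\ge j_1+2$, so that $\hat T_m=S_1$. The flatness of $\hat T$ at the index $m-1$, together with~(\ref{eq:l1}), gives
$$
\p_x\bigl(S_0-\Psi-\hat T_{m-1}\bigr)=\ka_x .
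$$
As before both sides vanish, so $\hat T_{m-1}=S_0-\Psi-G$ for some constant $G\in\End(H)$. Since $[U,S_0]=0$ we have $R_{m-2}S_0=0$. Therefore
$$
\hat T_{j_1}=-R_{j_1}\cdots R_{m-2}\,(\Psi+G).
$$
Because $\val(\Psi+G)\ge0$, Lemma~\ref{le:R} $(ii)$ implies that
\begin{equation}\label{eq:val}
\val\hat T_{j_1}\ \ge\ \hbar\left\lfloor\frac{m-1-j_1}{2n+1}\right\rfloor .
\end{equation}

On the other hand, $\{T_{j_1}:T\in\Ff\}$ is a finite dimensional complex vector space that does not depend on $m$. Elements with distinct valuations are linearly independent over $\C$, so $\val$ takes only finitely many values on its nonzero elements. When $m$ is so large that the right side of~(\ref{eq:val}) exceeds all these values, we must have $\hat T_{j_1}=0$. Then $\hat T=0$, so $S_1=0$, and Lemma~\ref{le:end} shows that $\Theta$ vanishes on $\Dd_m$.\QED

\end{document}
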